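\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\sT}{{\sf T}}
\newcommand{\normal}{{\sf N}}
\newcommand{\df}{{\sf df}}
\newcommand{\sD}{{\sf D}}
\newcommand{\sR}{{\sf R}}
\newcommand{\sW}{{\sf W}}
\newcommand{\de}{{\rm d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hb}{\hat\beta}
\newcommand{\xp}{\xi_\parallel}
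\newcommand{\ep}{\eta_\parallel}
\DeclareMathOperator*{\argmin}{arg\,min}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}

\title{Dimension free regression beyond ridge:\\ the exact law of convex $M$-estimators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ridge regression with random covariates is equivalent to a sequence model, in any dimension and with multiplicative accuracy. For nonlinear estimators, such as the Lasso, logistic regression or minimum norm interpolation in a general norm, sharp results are mostly confined to the proportional regime. They rest on Gordon's inequality, which compares only the optimal values of two random problems.

We prove an exact identity for the optimizers. For Gaussian covariates, a smooth and strongly convex $M$-estimator has the law of the solution of Gordon's auxiliary problem, reweighted by an explicit factor. This factor is bounded without reference to smoothness or curvature, so the comparison extends to every convex loss and penalty. It applies to all events, at every sample size.

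We deduce a dimension free theory of least squares with an arbitrary convex penalty, for any trace class covariance and any coefficient vector. The sequence model predicts the error up to $\widetilde O(n^{-1/2})$ times the noise level away from interpolation, and up to $\widetilde O(n^{-1/4})$ at interpolation, whenever the predicted risk is at most a constant times the noise variance. The approximation remains multiplicative as the risk vanishes. We obtain the rate $\widetilde O(n^{-1/2})$ for penalized logistic regression as well. In the proportional regime, the effective noise of any penalized least squares estimator is contiguous to a standard Gaussian vector.
\end{abstract}

\tableofcontents

\section{Introduction}

Given independent observations $(x_i,y_i)$, $i\le n$, most methods for linear prediction solve a convex problem
\begin{equation}\label{eq:M}
\hb\in\argmin_b\Big\{\frac1n\sum_{i=1}^n\ell\big(y_i,\ip{x_i}{b}\big)+\lambda P(b)\Big\}.
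\end{equation}
When the dimension $d$ is proportional to $n$ and the covariates are Gaussian, $\hb$ is known to behave like a denoiser in a sequence model. The noise level and the regularization of that model solve a few scalar equations \cite{BM12,TAH18,SC19,MM21,CMW23}.

Cheng and Montanari \cite{CM24} asked for a single theory that covers the classical, the sparse and the proportional regimes, as well as $d=\infty$, and that stays accurate when the risk is small. They built one for ridge regression. It has since been extended to kernels \cite{MS24}, random features \cite{DLM24} and analytic spectral filters \cite{Che26}. All of these estimators are linear in $y$, and the proofs analyze resolvents. For the general problem \eqref{eq:M}, three obstacles remain.

\smallskip
\noindent\emph{First,} sharp characterizations usually assume $n\asymp d$ and a well conditioned covariance, and their errors are additive. The same equations are used far outside this range, for instance to derive scaling laws \cite{DXG25}, without a comparable guarantee.

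\smallskip
\noindent\emph{Second,} the standard tool is the convex Gaussian min-max theorem \cite{Gor88,Sto13,TOH15}. It compares the optimal \emph{value} of \eqref{eq:M} with that of a simpler auxiliary problem. To locate the \emph{minimizer}, one must establish curvature and then take a square root. This is why the guarantees of \cite{MM21,CMW23} have errors of order $n^{-1/4}$ at best.

\smallskip
\noindent\emph{Third,} a comparison of values detects only changes that move the objective by more than its fluctuations. It does not see the largest coordinate of the error, or whether a given variable is selected.

\smallskip
There has been progress on each point. Dimension free upper bounds are available for general norms and losses \cite{KZSS21,ZKS22,ALSS26}. Han \cite{Han23} obtained exact asymptotics with vanishing risk for constrained least squares. First order expansions hold in the consistent regime \cite{BK19}, and debiased coordinates are asymptotically normal under suitable conditions \cite{BZ23}. Message passing gives finite sample results for sparse and robust regression with isotropic designs \cite{LW24}. To our knowledge, none of these results compares the law of $\hb$ with the law of the auxiliary solution, or gives a two-sided dimension free characterization for all convex penalties.

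In this paper we make that comparison, and find that it is an identity. Theorem~\ref{thm:exact} states that
\[
\Prb\big(\text{solution of the original problem}\in A\big)=\E\big[W;\ \text{solution of the auxiliary problem}\in A\big]
\]
for every Borel set $A$, with an explicit weight $W$. The weight is at most of order $\sqrt{n+d}$. For least squares it is at most of order $\sqrt n$ in any dimension, and of order one in the proportional regime. These bounds survive the passage to nonsmooth problems (Theorems~\ref{thm:general} and~\ref{thm:ls-law}). Thus anything that is sufficiently unlikely in the sequence model is unlikely for the estimator. From this we derive the dimension free characterization for least squares with any convex penalty (Theorem~\ref{thm:risk}), and its analogue for logistic regression (Theorem~\ref{thm:logistic}).

The proof of the identity is a computation of Kac--Rice type. Such computations have been used to find the exponential growth rate of the number of critical points of empirical risks \cite{MBB20,AMS25}, and the optimality conditions were used as a change of variables for the fixed design Lasso in \cite{Zho14}. We also use the observation of Godsil and Gutman \cite{GG81} that the expected determinant of a random skew matrix counts matchings. The new point is that the expected Jacobian of the original problem consists exactly of the diagonal coefficients of the Jacobian of Gordon's problem. The conic kinematic formula \cite{ALMT14} is an earlier exact result in the same spirit, for the probability that two cones intersect.

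Our results need Gaussian covariates, whereas \cite{CM24} allows a class of sub-Gaussian ones. They concern the realized error and do not separate bias from variance.

Section~\ref{sec:setting} describes the setting and the equivalent models. Section~\ref{sec:main} states the results, and Section~\ref{sec:applications} specializes them. The proofs are in Sections~\ref{sec:proof-exact} to~\ref{sec:proof-risk} and in the appendices.

\section{Setting and characterization}\label{sec:setting}

\paragraph{Penalized least squares in Hilbert space}
Let $\cH$ be a separable Hilbert space of dimension $d\le\infty$, and let $\Sigma$ be an injective trace class covariance operator. We observe, for $i\le n$ with $n\ge2$,
\[
y_i=\ip{x_i}{\beta}+\tau\varepsilon_i,\qquad x_i\sim\normal(0,\Sigma),\quad\varepsilon_i\sim\normal(0,1),\quad\tau>0,
\]
where all the $x_i$ and $\varepsilon_i$ are independent. Writing $X$ for the operator with rows $x_i$, we study
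\begin{equation}\label{eq:ls}
\hb_\lambda=\argmin_b\Big\{\frac1{2n}\|y-Xb\|^2+\lambda P(b)\Big\},\qquad
\hb_0=\argmin_b\{P(b):Xb=y\}.
\end{equation}
The excess risk of $b$ is $\|b-\beta\|_\Sigma^2$, where $\|b\|_\Sigma=\|\Sigma^{1/2}b\|$.

\begin{assumption}\label{ass}
The penalty $P:\cH\to(-\infty,\infty]$ is convex, lower semicontinuous and not identically infinite. For each $\lambda>0$, the minimizer $\hb_\lambda$ exists and is unique almost surely. If $d=\infty$ or $\lambda=0$, the sublevel sets of $P$ are bounded.
\end{assumption}

A statement about $\hb_0$ is said to hold with probability $1-\delta$ if, outside an event of probability $\delta$, it holds whenever the constrained problem has a unique solution with finite value.

\paragraph{Equivalent sequence model}
Let $g$ have independent standard normal coordinates in an eigenbasis of $\Sigma$. Then $\Sigma^{1/2}g\in\cH$ almost surely, and we read $\ip{g}{\Sigma^{1/2}b}$ as $\ip{\Sigma^{1/2}g}{b}$. For $\omega,\lambda_\star>0$, penalized least squares applied to the observation $\Sigma^{1/2}\beta+\omega g/\sqrt n$ is
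\begin{equation}\label{eq:seq}
\hb^s(g;\omega,\lambda_\star)=\argmin_b\Big\{\frac12\|b-\beta\|_\Sigma^2-\frac{\omega}{\sqrt n}\ip{g}{\Sigma^{1/2}(b-\beta)}+\lambda_\star P(b)\Big\}.
\end{equation}
This minimizer exists also when $d=\infty$. Indeed $P$ then grows at least linearly, and
$|\ip{g}{\Sigma^{1/2}b}|\le\|g_{\le k}\|\|b\|_\Sigma+\|\Sigma^{1/2}g_{>k}\|\|b\|$ for every $k$. Monotonicity of $\partial P$ gives
\begin{equation}\label{eq:lip}
\|\hb^s(g)-\hb^s(g')\|_\Sigma^2\le\frac\omega{\sqrt n}\ip{g-g'}{\Sigma^{1/2}(\hb^s(g)-\hb^s(g'))}.
\end{equation}
In particular $g\mapsto\hb^s(g)$ is $\omega/\sqrt n$-Lipschitz from $\ell_2$ to $\|\cdot\|_\Sigma$. Define the effective risk and degrees of freedom by
\[
\sR=\E\|\hb^s-\beta\|_\Sigma^2,\qquad \df=\E\,\sD(g),\qquad \sD(g)=\frac{\sqrt n}{\omega}\ip{g}{\Sigma^{1/2}(\hb^s(g)-\beta)}.
\]
By \eqref{eq:lip} with $g'=0$, the variable $\sD$ dominates a centered Gaussian, so $\df\ge0$. The effective parameters are defined by the usual equations
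\begin{equation}\label{eq:fp}
\omega^2=\tau^2+\sR,\qquad n\Big(1-\frac{\lambda}{\lambda_\star}\Big)=\df .
\end{equation}
For $P(b)=\|b\|^2/2$ we have $\df=\Tr(\Sigma(\Sigma+\lambda_\star)^{-1})$, and \eqref{eq:fp} is the system of \cite{CM24}. Our results hold for any solution of \eqref{eq:fp}. Appendix~\ref{app:existence} gives a general condition for existence.

\paragraph{Monotone equations with a Gaussian matrix}
The exact law is most simply stated for optimality conditions. For the rest of this section $d<\infty$. Let $G\in\R^{n\times d}$ have independent standard normal entries. Write $z=(u,v,m)\in\R^d\times\R^n\times\R^r$ with $r\ge0$, and put $S_Gz=(G^\sT v,-Gu,0)$. For a maximal monotone operator $\cT$, consider
\begin{equation}\label{eq:PO}
0\in\cT(z)+S_Gz .
\end{equation}
This covers \eqref{eq:M} whenever the labels depend on $r$ linear projections of the covariates. After whitening, collect those projections in $\bar X\in\R^{n\times r}$ and the remaining ones in $G$, and condition on $(\bar X,y)$. The problem becomes $\min_{u,m}\{L(\bar Xm+Gu)+h(u,m)\}$. Its optimality conditions are \eqref{eq:PO}, where $\cT$ is the subdifferential of $h(u,m)+L^*(v)$ plus the skew map $(0,-\bar Xm,\bar X^\sT v)$.

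We call $\cT$ \emph{regular} if it is $C^1$ and strongly monotone, and $\cT(0,0,m)\neq0$ for all $m$. Then \eqref{eq:PO} has a unique solution $\hat z=(\hat u,\hat v,\hat m)$.

\paragraph{Gordon's equations}
We say that $(\xi,\eta)\in\R^d\times\R^n$ \emph{represents $G$ at $z$} if there are unit vectors $e_u,e_v$ with $u=\|u\|e_u$ and $v=\|v\|e_v$ such that
\begin{equation}\label{eq:rep}
G^\sT e_v=\xi+\ep e_u,\qquad Ge_u=\eta+\xp e_v,\qquad \xp:=\ip{\xi}{e_u}\le0\le\ep:=\ip{\eta}{e_v}.
\end{equation}
Given $e_u$ and $e_v$, these relations fix everything except $\xp$ and $\ep$, whose sum must be $\ip{e_v}{Ge_u}$. So there is exactly one representing pair for each value of the \emph{index} $w=-\xp\ep>0$.

Substituting \eqref{eq:rep} into \eqref{eq:PO} eliminates $G$ and gives $\Phi_{\xi,\eta}(z)=0$, where
\begin{equation}\label{eq:AO}
\Phi_{\xi,\eta}(z)=\cT(z)+\big(\|v\|\xi+\alpha u,\ -\|u\|\eta+\gamma v,\ 0\big),\qquad
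\alpha=\frac{\ip{\eta}{v}}{\|u\|},\quad\gamma=-\frac{\ip{\xi}{u}}{\|v\|}.
\end{equation}
These are the optimality conditions of Gordon's auxiliary problem, in which $\ip{v}{Gu}$ is replaced by $\|v\|\ip{\xi}{u}+\|u\|\ip{\eta}{v}$. For regular $\cT$, they have at most one solution in the open set
\[
\cU=\{z:\ip{\xi}{u}<0<\ip{\eta}{v}\}
\]
(Lemma~\ref{lem:inj}). We denote it by $z^\circ(\xi,\eta)$.

\paragraph{The weight}
Fix $z\in\cU$ and put $G_0=e_v\xi^\sT+\eta e_u^\sT$. Let $P_u$ be the orthogonal projector onto $\{(u',0,0):u'\perp u\}$, and define $P_v$ similarly. The polynomial
\begin{equation}\label{eq:D}
D(s,t)=\det\big(\nabla\cT(z)+S_{G_0}+sP_u+tP_v\big)=\sum_{k,l}D_{kl}s^kt^l
\end{equation}
has nonnegative coefficients (Lemma~\ref{lem:det}). Set
\begin{equation}\label{eq:W}
W_z(\xi,\eta)=\sqrt{2\pi}\,(\ep-\xp)\,\Pi,\qquad \Pi=\frac{\sum_kD_{kk}(\alpha\gamma)^k}{D(\alpha,\gamma)}\in(0,1].
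\end{equation}
Finally, $W(\xi,\eta)$ is this quantity at $z=z^\circ(\xi,\eta)$, and is zero if there is no solution in $\cU$.

The factor $\Pi$ has a statistical meaning. Draw $(K,K')=(k,l)$ with probability proportional to $D_{kl}\alpha^k\gamma^l$. One can view $K$ as the number of degrees of freedom used by the coefficients, and $K'$ as the number absorbed by the samples. Then $\Pi$ is the probability that these two counts agree.

\section{Statement of main results}\label{sec:main}

\paragraph{Notation}
The letters $C,c$ denote positive universal constants that may change from line to line. Subscripts indicate further dependence. The vectors $\xi,\eta$ without hats are independent standard Gaussians when they appear under $\E$ or $\Prb$. The probability space may be enlarged by auxiliary randomness.

\subsection{The exact law}

\begin{theorem}[Exact law]\label{thm:exact}
Let $\cT$ be regular. Then for every Borel set $A$,
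\[
\Prb(\hat z\in A)=\E\big[W(\xi,\eta);\ z^\circ(\xi,\eta)\in A\big].
\]
More precisely, compute the coefficients $D_{kl}$ at $\hat z$ with $G_0=G-(I-e_ve_v^\sT)G(I-e_ue_u^\sT)$. Draw $w>0$ from the density proportional to $e^{-w}\sum_kD_{kk}w^k$, and let $(\hat\xi,\hat\eta)$ be the pair of index $w$ that represents $G$ at $\hat z$. Then $\hat z=z^\circ(\hat\xi,\hat\eta)$, and $(\hat\xi,\hat\eta)$ has density $W$ with respect to the standard Gaussian law.
\end{theorem}

Since $\Pi\le1$, the density has a bound that does not involve derivatives of $\cT$. This lets us drop regularity altogether.

\begin{theorem}[Arbitrary convex problems]\label{thm:general}
Let $\cT$ be maximal monotone. Let $E$ be the event that \eqref{eq:PO} has a solution, and let $\hat z$ be the solution of least norm. There is a random pair $(\hat\xi,\hat\eta)$ that represents $G$ at $\hat z$ on $E$, such that for all Borel $\varphi\ge0$,
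\begin{equation}\label{eq:dom}
\E\,\frac{\varphi(\hat\xi,\hat\eta)}{\hat\eta_\parallel-\hat\xi_\parallel}\le\sqrt{2\pi}\;\E\,\varphi(\xi,\eta).
\end{equation}
In particular, the Gaussian density of $(\hat\xi,\hat\eta)$ is at most $\sqrt{2\pi}(\|\xi\|+\|\eta\|)$. If $\cT$ depends measurably on a random vector independent of $G$, the same holds with $\varphi$ allowed to depend on that vector.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:general} applies to quantile regression, support vector machines, maximum margin classification and linear programs, with any covariance. The relative entropy of $(\hat\xi,\hat\eta)$ with respect to the Gaussian law is at most $\log(4\pi(n+d))$. By Talagrand's inequality \cite{Tal96}, this vector of dimension $n+d$ can therefore be coupled to a standard Gaussian one at mean squared distance at most $2\log(4\pi(n+d))$.
\end{remark}

\subsection{Least squares with a convex penalty}

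For the square loss the dimension disappears from the weight. Put
\[
\hat u=\Sigma^{1/2}(\hb_\lambda-\beta),\qquad\hat\omega=\big(\tau^2+\|\hat u\|^2\big)^{1/2},\qquad\rho=\|y-X\hb_\lambda\|.
\]

\begin{theorem}[Law of penalized least squares]\label{thm:ls-law}
Let Assumption~\ref{ass} hold and let $\lambda>0$. There are a random sequence $\hat g$ and random scalars $\hat g_0$, $N>0$ and $q\in[0,1]$ such that
\begin{align}
X^\sT(y-X\hb_\lambda)&=\rho\,\Sigma^{1/2}\big(\hat g-\sqrt N\,\hat u/\hat\omega\big),\label{eq:ls-a}\\
\rho&=\sqrt N\hat\omega-\ip{\hat g}{\hat u}-\tau\hat g_0=(1-q)\sqrt N\hat\omega.\label{eq:ls-b}
\end{align}
Moreover, for all Borel $\varphi\ge0$,
\begin{equation}\label{eq:ls-dom}
\E\,\frac{\varphi(\hat g,\hat g_0,N)}{\sW}\le\E\,\varphi(g,g_0,N_0),\qquad
\sW=C\sqrt{\frac{N}{1+nq(1-q)}},
\end{equation}
where $g$, $g_0\sim\normal(0,1)$ and $N_0\sim\chi^2_n$ are independent.
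\end{theorem}

When $\rho>0$, identity \eqref{eq:ls-a} says that the estimator is itself a sequence model estimator:
\begin{equation}\label{eq:is-seq}
\hb_\lambda=\hb^s(\hat g;\tilde\omega,\tilde\lambda),\qquad\tilde\omega=\hat\omega\sqrt{n/N},\quad\tilde\lambda=\frac{n\lambda\hat\omega}{\rho\sqrt N}.
\end{equation}
The next result replaces the random parameters by deterministic ones. Its error depends on two quantities,
\[
\kappa=\frac{\omega^2}{\tau^2}=1+\frac{\sR}{\tau^2},\qquad \chi=n+\Var(\sD),
\]
and the second enters only through its logarithm.

\begin{theorem}[Dimension free characterization]\label{thm:risk}
Let Assumption~\ref{ass} hold, let $\lambda\ge0$, and let $(\omega,\lambda_\star)$ solve \eqref{eq:fp}. Suppose $\log\chi\le x\le cn/\kappa^2$, and put
\[
\mathcal E_n=C\kappa\,\omega\sqrt{\frac{x}{n-\df+\sqrt{nx}}}.
\]
For any $f$ that is $1$-Lipschitz in $\|\cdot\|_\Sigma$, with probability at least $1-e^{-x}$,
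\[
\big|f(\hb_\lambda)-\E f(\hb^s)\big|\le\mathcal E_n,\qquad
\Big|\|\hb_\lambda-\beta\|_\Sigma-\sqrt{\sR}\Big|\le\mathcal E_n,\qquad
\Big|\frac{\rho}{\sqrt n}-\frac{\lambda}{\lambda_\star}\,\omega\Big|\le C\omega\sqrt{\frac{\kappa x}{n}} .
\]
If $\df$ is defined as a median of $\sD$ instead of its mean, the same holds with $\chi=n$.
\end{theorem}

\begin{remark}
There is no condition on the spectrum of $\Sigma$, on $\beta$, or on the curvature of $P$. With the median, the bound contains no trace of the dimension. With the mean, $\chi\le Cnd$ for every penalty, and $\chi\le4n$ for ridge regression. If $\kappa$ is bounded and $\df\le0.99\,n$, then $\mathcal E_n$ is of order $\tau\sqrt{x/n}$. This is optimal up to the logarithm, because ordinary least squares in dimension one fluctuates on the scale $\tau/\sqrt n$.
\end{remark}

\subsection{Logistic regression}

Let $2\le d<\infty$ and $\|\beta\|_\Sigma=1$. Suppose that $y_i\in\{\pm1\}$ with $\Prb(y_i=1\mid x_i)=\mathsf p(\ip{x_i}{\beta})$, for an arbitrary link $\mathsf p$. Let $\hb$ solve \eqref{eq:M} with $\ell(y,t)=\log(1+e^{-yt})$, $\lambda>0$ and a closed convex penalty $P$. We assume that $\hb$ exists and is unique almost surely. Dots denote derivatives of $\ell$ in $t$.

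The sequence model is the one familiar from the proportional regime \cite{SC19,SAH19,LGC21}. Let $S,Z$ be independent standard normals, and let $Y$ be a label with $\Prb(Y=1\mid S,Z)=\mathsf p(S)$. Given $\mu_\star\in\R$ and $\sigma_\star,\gamma_\star\ge0$, let $T$ solve $T+\gamma_\star\dot\ell(Y,T)=\mu_\star S+\sigma_\star Z$, and put
\[
V=\dot\ell(Y,T),\qquad\nu=\E[SV],\qquad\varrho^2=\E V^2,\qquad\alpha_\star=\E\,\frac{\ddot\ell(Y,T)}{1+\gamma_\star\ddot\ell(Y,T)}.
\]
With $e=\Sigma^{1/2}\beta$ and $g$ standard Gaussian in $e^\perp$, define
\[
\hb^s(g)=\argmin_b\Big\{\frac{\alpha_\star}2\|b-\mu_\star\beta\|_\Sigma^2+\ip{\nu e+\varrho g/\sqrt n}{\Sigma^{1/2}b}+\lambda P(b)\Big\}.
\]
Write $\Sigma^{1/2}\hb^s=\mu^se+u^s$ with $u^s\perp e$. The fixed point equations are
\begin{equation}\label{eq:fp-log}
\mu_\star=\E\mu^s,\qquad\sigma_\star^2=\E\|u^s\|^2,\qquad\sqrt n\,\gamma_\star\varrho=-\E\ip{g}{u^s}.
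\end{equation}

\begin{theorem}[Logistic regression]\label{thm:logistic}
Suppose that $\mathsf p(s)\in[1/M,1-1/M]$ for $|s|\le2$, and that \eqref{eq:fp-log} has a solution with $|\mu_\star|,\sigma_\star,\gamma_\star\le M$. Let $\log(nd)\le x\le c_Mn$. For any $f$ that is $1$-Lipschitz in $\|\cdot\|_\Sigma$, with probability at least $1-e^{-x}$,
\[
\big|f(\hb)-\E f(\hb^s)\big|\le C_M\sqrt{x/n}.
\]
\end{theorem}

The constants do not depend on $\Sigma$, $P$ or $d/n$, and $\sigma_\star$ may be arbitrarily small.

\section{Applications}\label{sec:applications}

\subsection{Proportional regime}

Here it is enough that the degrees of freedom, rather than the dimension, are proportional to $n$. The weight is then bounded.

\begin{corollary}\label{cor:contig}
In the setting of Theorem~\ref{thm:risk}, suppose that $\kappa\le M$, $1/M\le\df/n\le1-1/M$ and $\log\chi\le c_Mn$. Then for every Borel set $A$,
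\[
\Prb(\hat g\in A)\le C_M\,\Prb(g\in A)+e^{-c_Mn}.
\]
For $\log\chi\le x\le c_Mn$, the representation \eqref{eq:is-seq} holds with
$|\tilde\omega/\omega-1|+|\tilde\lambda/\lambda_\star-1|\le C_M\sqrt{x/n}$, with probability at least $1-e^{-x}$.
\end{corollary}

\begin{proof}
We have $n-\df\ge n/M$ and $\lambda/\lambda_\star\ge1/M$. By Theorem~\ref{thm:risk} and \eqref{eq:ls-dom}, the ratios $\hat\omega/\omega$, $N/n$ and $\rho\lambda_\star/(\sqrt n\omega\lambda)$ are within $C_M\sqrt{x/n}$ of one, with the stated probability. This gives the second claim. It also gives $|q-\df/n|\le C_M\sqrt{x/n}$. Taking $x=c_Mn$, we get $\sW\le C_M$ outside an event of probability $e^{-c_Mn}$, and \eqref{eq:ls-dom} gives the first claim.
\end{proof}

So every property that a Gaussian vector has with probability tending to one is inherited by $\hat g$. For the Lasso with $\Sigma=I$, the selected model is exactly $\{j:|\beta_j+\tilde\omega\hat g_j/\sqrt n|>\tilde\lambda\}$. For any penalty and any covariance in finite dimension, \eqref{eq:ls-a} gives
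\[
\hb_\lambda+\frac{\tilde\lambda}{n\lambda}\Sigma^{-1}X^\sT(y-X\hb_\lambda)=\beta+\frac{\tilde\omega}{\sqrt n}\Sigma^{-1/2}\hat g .
\]
The left side is the debiased estimator, with an oracle adjustment $n\lambda/\tilde\lambda\approx n-\df$. If $d\to\infty$ and $\log\chi=o(n)$, then with probability tending to one \emph{all} its coordinates are within $(1+o(1))\,\omega\sqrt{2(\Sigma^{-1})_{jj}\log d/n}$ of the truth. No sparsity is assumed.

\subsection{Vanishing risk and interpolation}

Taking $x=\log\chi$ in Theorem~\ref{thm:risk} gives a multiplicative statement.

\begin{corollary}\label{cor:mult}
Consider any sequence of problems for which \eqref{eq:fp} is solvable, $\kappa$ is bounded, $\log\chi=o(n)$, and
\[
\frac{\sR}{\tau^2}\cdot\frac{n-\df+\sqrt{n\log\chi}}{\log\chi}\longrightarrow\infty .
\]
Then $\|\hb_\lambda-\beta\|_\Sigma^2/\sR\to1$ in probability.
\end{corollary}

If $\df\le0.99\,n$, the condition says that the risk exceeds the parametric rate $\tau^2/n$ by more than a logarithmic factor. This one statement covers the Lasso, SLOPE, nuclear norm penalties and shape constraints, in the sparse, nonparametric and proportional regimes and between them. In this range it justifies the use of \eqref{eq:fp} for the Lasso with power law coefficients in \cite{DXG25}.

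For $\lambda=0$ the condition is $\sR/\tau^2\gg\sqrt{\log\chi/n}$. Above this level, the sequence model gives the exact leading order risk of the minimum norm interpolator for every norm, covariance and signal. In particular it determines whether overfitting is benign. Sharp constants were known in special cases, such as isotropic $\ell_1$ interpolation \cite{WDY22}, while the results for general norms were upper bounds \cite{KZSS21}.

\section{Proofs of Theorems \ref{thm:exact} and \ref{thm:general}}\label{sec:proof-exact}

\subsection{Proof of Theorem \ref{thm:exact}}

We perturb the equation by a constant vector $\zeta$. For both problems, the map from the solution to $\zeta$ is then a change of variables, and we compare the two Jacobians.

\paragraph{Part I: The two Jacobians}

\begin{lemma}\label{lem:det}
Let $M$ be a square matrix, and let $I,J$ be disjoint sets of indices with coordinate projectors $P_I,P_J$. Let $S$ be skew-symmetric, with independent standard normal entries $S_{ij}=-S_{ji}$ for $(i,j)\in I\times J$ and zeros elsewhere. Write $\det(M+sP_I+tP_J)=\sum D_{kl}s^kt^l$. Then
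\[
\E\det(M+S)=\sum_kk!\,D_{kk}.
\]
If $M+M^\sT$ is positive definite, then all $D_{kl}\ge0$ and $D_{00}>0$.
\end{lemma}

\begin{proof}
Let $M^B$ be $M$ with the rows and columns in $B$ deleted. Then $D_{kl}=\sum\det M^{A\cup B}$, summed over $A\subset I$ and $B\subset J$ with $|A|=k$, $|B|=l$. A matrix with positive definite symmetric part has positive determinant, which proves the last claim.

The polynomial $a\mapsto\det(M+a(E_{ij}-E_{ji}))$ is quadratic, with leading coefficient $\det M^{\{i,j\}}$. Its Gaussian average is therefore $\det M+\det M^{\{i,j\}}$. Averaging the entries of $S$ one at a time, we find that $\E\det(M+S)$ is the sum of $\det M^{A\cup B}$ over all matchings between sets $A\subset I$ and $B\subset J$. Two sets of size $k$ have $k!$ matchings.
\end{proof}

\begin{lemma}\label{lem:inj}
The map $\Phi=\Phi_{\xi,\eta}$ is injective on $\cU$. At every $z\in\cU$, we have $\Phi(z)=\cT(z)+S_{G_0}z$ and $\det\nabla\Phi(z)=D(\alpha,\gamma)>0$.
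\end{lemma}

\begin{proof}
For $z,z'\in\cU$, substitute $\ip{\xi}{u}=-\gamma\|v\|$ and $\ip{\eta}{v}=\alpha\|u\|$, and likewise at $z'$. This gives
\begin{align*}
\ip{\Phi(z)-\Phi(z')}{z-z'}={}&\ip{\cT(z)-\cT(z')}{z-z'}+(\alpha+\alpha')\big(\|u\|\|u'\|-\ip{u}{u'}\big)\\
&+(\gamma+\gamma')\big(\|v\|\|v'\|-\ip{v}{v'}\big),
\end{align*}
which is positive unless $z=z'$.

The formula for $\Phi(z)$ follows from $G_0^\sT v=\|v\|\xi+\alpha u$ and $G_0u=\|u\|\eta-\gamma v$. The map $\|v\|\xi+\ip{\eta}{v}u/\|u\|$ has derivative $\alpha(I-e_ue_u^\sT)$ in $u$, and derivative $\xi e_v^\sT+e_u\eta^\sT=G_0^\sT$ in $v$. The second block is symmetric to the first. Hence $\nabla\Phi=\nabla\cT+S_{G_0}+\alpha P_u+\gamma P_v$.
\end{proof}

\paragraph{Part II: An identity at a fixed point}
Fix a deterministic $z$ with $u,v\ne0$. Write $G=G_0+G'$, where $G'=(I-e_ve_v^\sT)G(I-e_ue_u^\sT)$. Then
\[
G_0=a\,e_ve_u^\sT+e_v\xi_\perp^\sT+\eta_\perp e_u^\sT,
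\]
where $a$, $\xi_\perp$ and $\eta_\perp$ are standard Gaussians in $\R$, $e_u^\perp$ and $e_v^\perp$. These three and $G'$ are independent. Draw $w$ as in the theorem, with $z$ in place of $\hat z$, and let $(\xi_w,\eta_w)$ be the representing pair. Its conditional law given $G$ depends only on $G_0$, and $G_0=e_v\xi_w^\sT+\eta_we_u^\sT$.

Apply Lemma~\ref{lem:det} in orthonormal bases that contain $e_u$ and $e_v$:
\[
\E\big[\det(\nabla\cT(z)+S_G)\mid G_0\big]=\sum_kk!\,D_{kk}=\int_0^\infty e^{-w}\sum_kD_{kk}w^k\,\de w .
\]
This is exactly the normalizing constant of the density of $w$. Therefore, for Borel $\varphi\ge0$,
\[
\E\big[\det(\nabla\cT(z)+S_G)\,\varphi(\xi_w,\eta_w)\big]=\E\int_0^\infty e^{-w}\sum_kD_{kk}w^k\,\varphi(\xi_w,\eta_w)\,\de w .
\]
The map $(\xp,\ep)\mapsto(a,w)=(\xp+\ep,-\xp\ep)$ is a bijection from $\{\xp<0<\ep\}$ onto $\R\times(0,\infty)$. Its Jacobian is $\ep-\xp$, and $a^2+2w=\xp^2+\ep^2$. Thus
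\[
\frac{e^{-a^2/2}}{\sqrt{2\pi}}\,e^{-w}\,\de a\,\de w=\sqrt{2\pi}\,(\ep-\xp)\,\frac{e^{-(\xp^2+\ep^2)/2}}{2\pi}\,\de\xp\,\de\ep .
\]
Since $w=\alpha\gamma$, Lemma~\ref{lem:inj} gives $\sum_kD_{kk}w^k=\Pi\det\nabla\Phi(z)$. We conclude that
\begin{equation}\label{eq:key}
\E\big[\det(\nabla\cT(z)+S_G)\,\varphi(\xi_w,\eta_w)\big]
=\E\big[W_z(\xi,\eta)\det\nabla\Phi_{\xi,\eta}(z)\,\varphi(\xi,\eta);\ z\in\cU\big].
\end{equation}

\paragraph{Part III: Integrating over perturbations}
A superscript $\zeta$ marks the objects attached to the operator $\cT-\zeta$. For fixed $G$, the map $F(z)=\cT(z)+S_Gz$ is $C^1$ and strongly monotone, hence a diffeomorphism, and $\hat z^\zeta=F^{-1}(\zeta)$. Also $F(z)=\Phi_{\xi_w,\eta_w}(z)$. For Borel $\varphi\ge0$ we change variables by $F$, apply \eqref{eq:key}, and change variables back by the injective map $\Phi$:
\begin{align*}
\int\E\,\varphi(\zeta,\hat\xi^\zeta,\hat\eta^\zeta)\,\de\zeta
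&=\int\E\big[\det\nabla F(z)\,\varphi(\Phi_{\xi_w,\eta_w}(z),\xi_w,\eta_w)\big]\de z\\
&=\E\int_{\cU}W_z(\xi,\eta)\det\nabla\Phi(z)\,\varphi(\Phi(z),\xi,\eta)\,\de z\\
&=\int\E\big[W^\zeta(\xi,\eta)\,\varphi(\zeta,\xi,\eta)\big]\de\zeta .
\end{align*}
So $(\hat\xi^\zeta,\hat\eta^\zeta)$ has Gaussian density $W^\zeta$ for almost every $\zeta$.

\paragraph{Part IV: Removing the perturbation}
We first check that $\hat u\neq0$ almost surely. If $\hat u=0$, the last two blocks of \eqref{eq:PO} force $(\hat v,\hat m)$ to equal a deterministic point $(v_0,m_0)$. The first block then prescribes $G^\sT v_0$. This has probability zero if $v_0\ne0$, and is excluded by regularity if $v_0=0$. In the same way $\hat v\ne0$. Hence $\hat z\in\cU$ solves Gordon's equations for $(\hat\xi,\hat\eta)$. That is, $\hat z=z^\circ(\hat\xi,\hat\eta)$ and $W(\hat\xi,\hat\eta)>0$.

Take $\zeta\to0$ along values for which Part III applies, and let $\varphi\ge0$ be bounded and continuous. Given $G$, we have $\hat z^\zeta\to\hat z$, and the law of $w$ converges. So $(\hat\xi^\zeta,\hat\eta^\zeta,W^\zeta(\hat\xi^\zeta,\hat\eta^\zeta))$ converges in law to the same triple at $\zeta=0$. Part III gives $\E[(\varphi/W^\zeta)(\hat\xi^\zeta,\hat\eta^\zeta)]\le\E\varphi(\xi,\eta)$, and Fatou's lemma yields
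\[
\E\big[(\varphi/W)(\hat\xi,\hat\eta)\big]\le\E\varphi(\xi,\eta).
\]
This extends to Borel $\varphi\ge0$, so the density of $(\hat\xi,\hat\eta)$ exists and is at most $W$.

Conversely, $W^\zeta\to W$ on $\{W>0\}$ by the inverse function theorem. Since $\E W^\zeta=1$, Fatou's lemma gives $\E W\le1$. The density therefore equals $W$.\qed

\subsection{Proof of Theorem \ref{thm:general}}\label{sec:approx}

\paragraph{Part I: Approximation by regular operators}
We use two standard facts \cite[Chapter 23]{BC11}. If a maximal monotone operator $\mathcal A$ has a zero, then the zero of $\mathcal A+\delta I$ converges to its zero of least norm as $\delta\downarrow0$. The Yosida approximation $\mathcal A_\epsilon$ is monotone and Lipschitz, and $\mathcal A_\epsilon(z+\epsilon a)=a$ whenever $a\in\mathcal A(z)$.

Let $z_\delta$ solve \eqref{eq:PO} for $\cT+\delta I$, so that $z_\delta\to\hat z$ on $E$. Put $a=-(\delta I+S_G)z_\delta\in\cT(z_\delta)$. The point $z_\delta+\epsilon a$ solves the equation for $\cT_\epsilon+\delta I$ up to the residual $\epsilon(\delta I+S_G)a$. By strong monotonicity, the exact solution of that equation tends to $z_\delta$ as $\epsilon\downarrow0$.

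Next, convolve $\cT_\epsilon$ with a narrow symmetric mollifier, and add a small generic constant to its first block. After adding $\delta I$ the operator is regular, and the solution has moved arbitrarily little. A diagonal argument gives regular operators $\cT^{(j)}$ whose solutions converge to $\hat z$ in probability on $E$.

\paragraph{Part II: Passing to the limit}
By Theorem~\ref{thm:exact}, the representing pairs for $\cT^{(j)}$ satisfy \eqref{eq:dom}. Their Gaussian densities are at most $\sqrt{2\pi}(\|\xi\|+\|\eta\|)$, so they are tight. Pass to a subsequence along which their joint law with $G$ and the unit vectors $e_u,e_v$ converges.

The relations \eqref{eq:rep} are closed, so they hold in the limit. On $E$, so do $\hat u=\|\hat u\|e_u$ and $\hat v=\|\hat v\|e_v$. For bounded continuous $\varphi\ge0$, the integrand on the left of \eqref{eq:dom} is lower semicontinuous, so \eqref{eq:dom} holds in the limit. It then extends to Borel $\varphi$. If $\cT$ depends on an independent random vector, we apply Theorem~\ref{thm:exact} conditionally and include that vector in the joint law.\qed

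\section{Proof of Theorem \ref{thm:ls-law}}\label{sec:proof-ls}

\paragraph{Part I: Finite dimension}
Treat the noise as one more column of the design. Put $G=(X\Sigma^{-1/2},\varepsilon)\in\R^{n\times(d+1)}$ and $u=(\Sigma^{1/2}(\beta-b),\tau)$, so that $y-Xb=Gu$. Let $h(u)$ equal $n\lambda P(b)$ when the last coordinate of $u$ is $\tau$, and $+\infty$ otherwise. The optimality conditions of \eqref{eq:ls} are \eqref{eq:PO} with $\cT(u,v)=(\partial h(u),v)$. At the solution, $\|u\|=\hat\omega$ and $v=y-X\hb_\lambda$.

Let $(\hat\xi,\hat\eta)$ be the pair of Theorem~\ref{thm:general}. Since $Ge_u=(\rho/\hat\omega)e_v$, the second relation in \eqref{eq:rep} shows that
\[
\hat\eta=\hat\eta_\parallel e_v,\qquad\rho/\hat\omega=\hat\eta_\parallel+\hat\xi_\parallel .
\]
Set $N=\|\hat\eta\|^2=\hat\eta_\parallel^2$, $\hat\xi=(\hat g,-\hat g_0)$ and $q=-\hat\xi_\parallel/\hat\eta_\parallel\in[0,1]$. Then the last display gives \eqref{eq:ls-b}. The first $d$ coordinates of the first relation in \eqref{eq:rep} give \eqref{eq:ls-a}.

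\paragraph{Part II: The weight}
The approximations of Section~\ref{sec:approx} have the form $\cT^{(j)}(u,v)=(\cT_1^{(j)}(u),\vartheta v)$, with a constant $\vartheta=\vartheta_j>0$. At their solutions $Gu=\vartheta v$, so again $\eta=\ep e_v$, and $G_0$ has range in the span of $e_v$. The subspace $e_v^\perp$ therefore decouples in \eqref{eq:D}:
\[
D(s,t)=(\vartheta+t)^{n-1}\tilde D(s),
\]
where $\tilde D$ has nonnegative coefficients.

From $\vartheta\|v\|=\|u\|(\ep+\xp)$ we get $\gamma/(\vartheta+\gamma)=-\xp/\ep=q$. Thus the counts $K,K'$ defined after \eqref{eq:W} are independent, and $K'$ is binomial with parameters $n-1$ and $q$. Hence
\[
\Pi\le\max_k\Prb(K'=k)\le\frac{C}{\sqrt{1+nq(1-q)}}.
\]
Also $\ep-\xp\le2\sqrt N$. So $W\le\sW$, and \eqref{eq:ls-dom} holds for each approximation. It passes to the limit as in Section~\ref{sec:approx}, because $\sW$ is continuous in $(N,q)$.

\paragraph{Part III: Infinite dimension}
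Let $Q_k$ project onto the top $k$ eigenvectors of $\Sigma$. Replace $x_i$ by $Q_kx_i$, both in the model and in \eqref{eq:ls}. This is a $k$-dimensional problem with penalty $b'\mapsto\min\{P(b):Q_kb=b'\}$. That penalty is closed and convex, because the sublevel sets of $P$ are weakly compact. Parts I and II apply to one of its minimizers. We write this minimizer as $Q_k\hb^{(k)}$, where $\hb^{(k)}\in\cH$ attains the minimum in the penalty.

The $\hb^{(k)}$ are bounded, and $XQ_k\to X$ in operator norm. By lower semicontinuity, every weak limit point minimizes \eqref{eq:ls}. So $\hb^{(k)}$ and $Q_k\hb^{(k)}$ converge weakly to $\hb_\lambda$, almost surely. Since $X$ and $\Sigma^{1/2}$ are compact, the residuals and the vectors $\hat u$ converge in norm.

By \eqref{eq:ls-dom}, the variables $(\Sigma^{1/2}\hat g^{(k)},\hat g_0^{(k)},N^{(k)},q^{(k)})$ are tight in $\cH\times\R^3$. Take a subsequential limit in law, jointly with the data. Weak convergence of a bounded sequence is uniform on compact sets of test vectors, so $\ip{\hat g}{\hat u}$ converges as well. Thus \eqref{eq:ls-a} and \eqref{eq:ls-b} hold in the limit, and \eqref{eq:ls-dom} follows from Fatou's lemma.\qed

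\section{Proof of Theorem \ref{thm:risk}}\label{sec:proof-risk}

We use two forms of Gaussian concentration, both valid for infinite sequences with the $\ell_2$ distance \cite{Led96}. An $L$-Lipschitz function of $g$ deviates from its mean by more than $Lt$ with probability at most $2e^{-t^2/2}$. If $\Prb(g\in A)\ge e^{-x}$, then $g$ is within distance $\sqrt{2x}+t$ of $A$ with probability at least $1-e^{-t^2/2}$.

The variable $\sD$ need not concentrate, and we will not need it to. Instead we move $\hat g$ slightly, so that $\sD$ falls on a favorable side of $\df$. We treat $\lambda>0$ first.

\paragraph{Part I: A good event}
Write $u(g)=\Sigma^{1/2}(\hb^s(g)-\beta)$ and $\omega(g)=(\tau^2+\|u(g)\|^2)^{1/2}$. The function $\omega(g)$ is $\omega/\sqrt n$-Lipschitz, and $\E\,\omega(g)^2=\omega^2$. By Cantelli's inequality, each of the sets
\[
A_+=\{g:\sD(g)\ge\df-1\},\qquad A_-=\{g:\sD(g)\le\df+1\}
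\]
has probability at least $1/\chi\ge e^{-x}$. For the median this is immediate. So, outside an event of probability $e^{-4x}$, the triple $(g,g_0,N_0)$ satisfies
\begin{gather*}
|\sqrt{N_0}-\sqrt n|+|g_0|+{\rm dist}(g,A_+)+{\rm dist}(g,A_-)\le C\sqrt x,\\
|\omega(g)-\omega|+\big|\|u(g)\|-\sqrt\sR\big|+|f(\hb^s(g))-\E f(\hb^s)|\le C\omega\sqrt{x/n}.
\end{gather*}
By \eqref{eq:ls-dom} and Cauchy--Schwarz, $(\hat g,\hat g_0,N)$ satisfies the same bounds outside an event of probability $C\sqrt ne^{-2x}\le e^{-x}$. Here we used that $x\ge\log n$, and that $n$ is large because $\log n\le cn$. The rest of the argument is deterministic.

Put $\rho_\star=\sqrt n\,\omega\lambda/\lambda_\star$, which by \eqref{eq:fp} equals $\omega(n-\df)/\sqrt n$. Choose $g'$ with $\|\hat g-g'\|\le C\sqrt x$, taking $g'\in A_+$ if $\rho\ge\rho_\star$ and $g'\in A_-$ otherwise. Let
\[
u'=u(g'),\qquad\omega'=\omega(g'),\qquad\Delta=\hat u-u'.
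\]
By the Lipschitz property, the second line of bounds above also holds at $g'$. In particular $\omega/2\le\omega'\le2\omega$. It suffices to bound $\|\Delta\|$ and $|\rho-\rho_\star|$.

\paragraph{Part II: Monotonicity}
By \eqref{eq:ls-a} and \eqref{eq:seq},
\[
\rho\,\Sigma^{1/2}\big(\hat g-\sqrt N\hat u/\hat\omega\big)\in n\lambda\,\partial P(\hb_\lambda),\qquad
\rho_\star\Sigma^{1/2}\big(g'-\sqrt nu'/\omega\big)\in n\lambda\,\partial P(\hb^s(g')).
\]
Define
\begin{gather*}
B=\hat\omega\omega'-\tau^2-\ip{\hat u}{u'},\qquad
\rho'=\sqrt N\omega'-\ip{\hat g}{u'}-\tau\hat g_0,\\
e=\Big(\frac{\sqrt n}\omega-\frac{\sqrt N}{\omega'}\Big)u'+\hat g-g'.
\end{gather*}
Then $\|e\|\le C\sqrt x$. Using \eqref{eq:ls-b},
\begin{align*}
\ip{\sqrt N\hat u/\hat\omega-\hat g}{\Delta}&=\rho-\rho'+\sqrt NB/\hat\omega,\\
\ip{\sqrt nu'/\omega-g'}{\Delta}&=\rho-\rho'-\sqrt NB/\omega'+\ip{e}{\Delta}.
\end{align*}
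Monotonicity of $\partial P$ therefore gives
\[
(\rho-\rho_\star)(\rho-\rho')+\sqrt NB\Big(\frac\rho{\hat\omega}+\frac{\rho_\star}{\omega'}\Big)\le\rho_\star\ip{e}{\Delta}.
\]
Moreover,
\begin{equation}\label{eq:rho-prime}
\rho'-\rho_\star=\big(\sqrt N\omega'-\sqrt n\omega\big)-\ip{\hat g-g'}{u'}-\tau\hat g_0-\frac\omega{\sqrt n}\big(\sD(g')-\df\big).
\end{equation}
The first three terms are at most $C\omega\sqrt x$ in absolute value. By the choice of $g'$, it follows that $(\rho-\rho_\star)(\rho'-\rho_\star)\le\delta|\rho-\rho_\star|$, with $\delta=C\omega\sqrt x$. We arrive at
\begin{equation}\label{eq:master}
(\rho-\rho_\star)^2+\sqrt NB\Big(\frac\rho{\hat\omega}+\frac{\rho_\star}{\omega'}\Big)\le\delta|\rho-\rho_\star|+C\rho_\star\sqrt x\,\|\Delta\|.
\end{equation}

\paragraph{Part III: Curvature from the noise}
Let $U=(\hat u,\tau)$ and $U'=(u',\tau)$. The vector $U-U'=(\Delta,0)$ is orthogonal to the last axis, so the parallelogram spanned by $U$ and $U'$ has area at least $\tau\|\Delta\|$. Hence
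\begin{equation}\label{eq:B}
B=\|U\|\|U'\|-\ip{U}{U'}\ge\frac{\|U\|^2\|U'\|^2-\ip{U}{U'}^2}{2\|U\|\|U'\|}\ge\frac{\tau^2\|\Delta\|^2}{2\hat\omega\omega'}.
\end{equation}

Suppose that $\|\Delta\|\ge\omega'$. Then $\hat\omega\le2\|\Delta\|$, and \eqref{eq:B} gives
\[
\frac{\sqrt NB}{\hat\omega}\ge\frac{c\sqrt n\,\omega}\kappa>\delta,\qquad
\frac{\sqrt NB}{\omega'}\ge\frac{c\sqrt n\,\|\Delta\|}\kappa>\delta+C\sqrt x\|\Delta\|,
\]
because $\kappa^2x/n$ is small. This contradicts \eqref{eq:master}, since $|\rho-\rho_\star|\le\rho+\rho_\star$ and $\rho_\star>0$. So $\|\Delta\|\le\omega'$ and $\hat\omega\le2\omega'$.

Now use $\delta|\rho-\rho_\star|-(\rho-\rho_\star)^2\le\min\{\delta^2,\delta(\rho+\rho_\star)\}$, and divide \eqref{eq:master} by $\rho+\rho_\star$:
\[
\frac{c\sqrt n}{\kappa\omega}\|\Delta\|^2\le\min\Big\{\frac{\delta^2}{\rho_\star},\,\delta\Big\}+C\sqrt x\|\Delta\|.
\]
Substituting the values of $\delta$ and $\rho_\star$,
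\[
\|\Delta\|^2\le C\omega^2\Big(\frac{\kappa x}{n-\df+\sqrt{nx}}+\frac{\kappa^2x}n\Big).
\]
As $\df\ge0$, this gives $\|\Delta\|\le\mathcal E_n$ and proves the first two claims. Returning to \eqref{eq:master},
\[
(\rho-\rho_\star)^2\le\delta^2+C\rho_\star\sqrt x\,\mathcal E_n\le C\kappa\omega^2x,
\]
which is the third claim.

\paragraph{Part IV: Interpolation}
Let $(\omega,\lambda_\star)$ solve \eqref{eq:fp} with $\lambda=0$, so that $\df=n$. Run the argument above for $\hb_\lambda$ with this same pair, where $\lambda>0$ is so small that $\rho_\star=\sqrt n\omega\lambda/\lambda_\star\le\omega$. The only change is an additional term $-\rho_\star$ on the right of \eqref{eq:rho-prime}, which is absorbed into $\delta$. Bounding the minimum in Part III by $\delta$, we obtain the first two claims for $\hb_\lambda$, with $\df=n$ in $\mathcal E_n$.

When the constrained problem has a unique solution, $P(\hb_\lambda)\le P(\hb_0)$ and $X\hb_\lambda\to y$ as $\lambda\downarrow0$. So $\hb_\lambda\to\hb_0$ weakly, hence in $\|\cdot\|_\Sigma$, and the bounds pass to the limit. The third claim is trivial for $\lambda=0$.\qed

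\appendix

\section{Existence of the effective parameters}\label{app:existence}

The following argument is a variant of the Hilbert space method of \cite{BKo23}.

\begin{proposition}
Let $d<\infty$ and $\lambda>0$. Suppose that $P$ is closed and convex, with bounded sublevel sets and a unique minimizer. Then \eqref{eq:fp} has a solution.
\end{proposition}

\begin{proof}
Over square integrable functions $u=u(g)$, minimize the convex functional
\[
\tfrac12L(u)_+^2+n\lambda\,\E P(\beta+\Sigma^{-1/2}u),\qquad L(u)=\sqrt n\,(\tau^2+\E\|u\|^2)^{1/2}-\E\ip{g}{u}.
\]
On a sublevel set $\E\|u\|$ is bounded, because $P$ grows at least linearly. For large $K$ we have $\E\ip{g}{u}\le K\E\|u\|+\frac12(\E\|u\|^2)^{1/2}$. So the sublevel sets are bounded in $L^2$, and a minimizer $u$ exists.

If $L(u)\le0$, the first term has zero derivative at $u$. Then $u$ minimizes the second term and is constant, which gives $L(u)>0$, a contradiction. Hence $L(u)>0$. Put $\omega^2=\tau^2+\E\|u\|^2$ and $\lambda_\star=\sqrt n\omega\lambda/L(u)$. The optimality condition says that $u=\Sigma^{1/2}(\hb^s(g;\omega,\lambda_\star)-\beta)$, and the definition of $L$ gives the second equation in \eqref{eq:fp}.
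\end{proof}

\section{Proof of Theorem \ref{thm:logistic}}

Constants in this appendix depend on $M$. Put $\epsilon=\sqrt{x/n}$ and $\rho_\star=\sqrt n\varrho$. Both $\alpha_\star$ and $\varrho$ lie in $[c,1]$. Gaussian integration by parts gives $\E[ZV]=\alpha_\star\sigma_\star$, and $g\mapsto\Sigma^{1/2}\hb^s(g)$ is $C/\sqrt n$-Lipschitz.

\paragraph{Part I: The two solutions}
Write $X\Sigma^{-1/2}=se^\sT+G$, where $s=X\beta$. Then $G$ is a standard Gaussian matrix on $e^\perp$, independent of $(s,y)$. Put
\begin{gather*}
\theta=\Sigma^{1/2}\hb=\mu e+u\quad(u\perp e),\qquad t=X\hb,\qquad v_i=\dot\ell(y_i,t_i),\\
\sigma=\|u\|,\qquad\rho=\|v\|>0,
\end{gather*}
and let $h(\theta)=n\lambda P(\Sigma^{-1/2}\theta)$. Theorem~\ref{thm:general} provides a pair, which we write $(\xi,\eta)$ without hats, such that
\begin{equation}\label{eq:log-kkt}
t+\gamma v=\mu s+\sigma\eta,\qquad -\big(\ip{s}{v}e+\rho\xi+ae_u\big)\in\partial h(\theta).
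\end{equation}
Here $a=\ip{\eta}{v}\ge0$ and $\gamma=-\ip{\xi}{u}/\rho\ge0$.

Define $t'$ and $v'$ by $v'_i=\dot\ell(y_i,t'_i)$ and $t'+\gamma_\star v'=\mu_\star s+\sigma_\star\eta$, and put $\rho'=\|v'\|$. For a vector $\xi'$ to be chosen, let $\theta'=\Sigma^{1/2}\hb^s(\xi')=\mu'e+u'$ and $\sigma'=\|u'\|$. Then
\begin{equation}\label{eq:log-seq}
-\big(n(\nu+\alpha_\star(\mu'-\mu_\star))e+\rho_\star\xi'+n\alpha_\star u'\big)\in\partial h(\theta').
\end{equation}

With probability at least $1-e^{-x}$, the following hold.
\begin{enumerate}
\item $\|s\|,\|\eta\|\le2\sqrt n$, and each of the eight cells $\{i:\pm s_i\in[1,2],\ \pm\eta_i\in[1,2],\ y_i=\pm1\}$ has at least $cn$ elements.
\item $|\ip{s}{v'}-n\nu|+|\ip{\eta}{v'}-n\alpha_\star\sigma_\star|+\sqrt n|\rho'-\rho_\star|\le Cn\epsilon$.
\item For either prescribed sign, there is $\xi'$ with $\|\xi-\xi'\|\le C\sqrt n\epsilon$ such that $\pm(\ip{\xi'}{u'}+\gamma_\star\rho_\star)\le1$ and
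\[
|\mu'-\mu_\star|+|\sigma'-\sigma_\star|+|f(\hb^s(\xi'))-\E f(\hb^s)|\le C\epsilon.
\]
\end{enumerate}
Indeed, suppose first that $(\xi,\eta)$ is standard Gaussian and independent of $(s,y)$. Then these properties fail with probability at most $e^{-4x}$. The first two are tail bounds for independent sums, since $|v_i'|\le1$. The third follows as in Section~\ref{sec:proof-risk}, from \eqref{eq:fp-log} and $\Var\ip{g}{u^s}\le Cd$. Theorem~\ref{thm:general} and Cauchy--Schwarz then bound the actual failure probability by $C\sqrt{n+d}\,e^{-2x}\le e^{-x}$.

We choose $\xi'$ for the sign of $\rho-\rho_\star$. It remains to prove that $\|\theta-\theta'\|\le C\epsilon$.

\paragraph{Part II: Monotonicity}
Put
\begin{gather*}
\cR=\epsilon+\|\theta-\theta'\|+\|v-v'\|/\sqrt n,\qquad H^2=\|u-u'\|^2-(\sigma-\sigma')^2\ge0,\\
Q=\ip{v-v'}{t-t'},\qquad A=\gamma\rho-\gamma_\star\rho_\star .
\end{gather*}
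Monotonicity of $\partial h$, applied to \eqref{eq:log-kkt} and \eqref{eq:log-seq}, gives ${\rm I}+{\rm II}+{\rm III}\le0$, where
\begin{align*}
{\rm I}&=\big(\ip{s}{v}-n\nu-n\alpha_\star(\mu'-\mu_\star)\big)(\mu-\mu')\\
&\ge(\mu-\mu_\star)\ip{s}{v-v'}-Cn\epsilon\cR,\\
{\rm II}&=\ip{ae_u-n\alpha_\star u'}{u-u'}\ge(a-n\alpha_\star\sigma')(\sigma-\sigma')+\tfrac12n\alpha_\star H^2\\
&\ge(\sigma-\sigma_\star)\ip{\eta}{v-v'}+\tfrac12n\alpha_\star H^2-Cn\epsilon\cR,\\
{\rm III}&=\ip{\rho\xi-\rho_\star\xi'}{u-u'}=(\rho-\rho_\star)\big(\ip{\xi}{u}-\ip{\xi'}{u'}\big)+\ip{\xi-\xi'}{\rho_\star u-\rho u'}\\
&\ge-(\rho-\rho_\star)A-Cn\epsilon\cR .
\end{align*}
The last step uses $\ip{\xi}{u}=-\gamma\rho$ and the choice of $\xi'$. The equations for $t$ and $t'$ give
\begin{align*}
(\mu-\mu_\star)\ip{s}{v-v'}+(\sigma-\sigma_\star)\ip{\eta}{v-v'}&=Q+\ip{\gamma v-\gamma_\star v'}{v-v'}\\
&\ge Q+(\gamma\rho-\gamma_\star\rho')(\rho-\rho').
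\end{align*}
Finally,
\[
(\gamma\rho-\gamma_\star\rho')(\rho-\rho')-(\rho-\rho_\star)A=(\rho_\star-\rho')\big(A+\gamma_\star(\rho-\rho')\big).
\]
Combining these estimates,
\begin{equation}\label{eq:log-master}
Q+cnH^2\le Cn\epsilon\big(\cR+|A|/\sqrt n\big).
\end{equation}

\paragraph{Part III: Curvature from the labels}
Put $\Lambda_0=|\mu-\mu_\star|+|\sigma-\sigma_\star|$ and $\Lambda=\Lambda_0+|\log((1+\gamma)/(1+\gamma_\star))|$. We claim that
\begin{equation}\label{eq:log-claims}
|A|\le C\sqrt n(\Lambda+\cR),\qquad Q\ge cn\min(\Lambda,\Lambda^2).
\end{equation}

If $\gamma\le\gamma_\star+1$, the first bound follows from $\rho\le\sqrt n$ and $|\gamma-\gamma_\star|\le C\Lambda$. Otherwise $\Lambda\ge c$. Write $m_i=\mu s_i+\sigma\eta_i$. Since $|v_i|\le e^{-y_it_i}$ and $y_it_i=y_im_i+\gamma|v_i|$, we have $\gamma|v_i|\le1+|m_i|+\log(1+\gamma)$. Hence $\gamma\rho\le C\sqrt n(1+\Lambda)$, and the first bound follows again.

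For the second bound, take the cell in which $s_i$, $\eta_i$ and $y_i$ have the signs of $\mu-\mu_\star$, $\sigma-\sigma_\star$ and $\gamma-\gamma_\star$, respectively. On this cell $|t_i'|\le C$ and $-y_iv_i'\ge c$. Therefore
\[
(t_i-t_i')+\gamma(v_i-v_i')=(\mu-\mu_\star)s_i+(\sigma-\sigma_\star)\eta_i-(\gamma-\gamma_\star)v_i'\ge\Lambda_0+c|\gamma-\gamma_\star|.
\]
As $0\le\ddot\ell\le1$, this gives $t_i-t_i'\ge c_K\Lambda$ whenever $\gamma\le K$.

If $\gamma>K$ for a large constant $K$, then $y_i=1$ on the cell and $t_i=m_i+\gamma/(1+e^{t_i})$, with $m_i\ge\Lambda_0-C$. This forces both $t_i\ge\Lambda_0-C$ and $t_i\ge\frac12\log\gamma$, so again $t_i-t_i'\ge c\Lambda$.

Since $\ddot\ell\ge c$ on $[t_i',t_i'+1]$, each index in the cell contributes at least $c\min(\Lambda,\Lambda^2)$ to $Q$. The other indices contribute nonnegative terms. This proves \eqref{eq:log-claims}.

Put $J=\|v-v'\|/\sqrt n$. We have $Q\ge nJ^2$ because $\ddot\ell\le1$, and $\cR\le C(\epsilon+\Lambda+J+H)$. So \eqref{eq:log-master} and \eqref{eq:log-claims} yield
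\[
\min(\Lambda,\Lambda^2)+J^2+H^2\le C\epsilon\,(\epsilon+\Lambda+J+H).
\]
For $\epsilon$ below a constant, this forces $\Lambda+J+H\le C\epsilon$. Hence $\|\theta-\theta'\|\le\cR\le C\epsilon$.\qed

\end{document}
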